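\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\check{\mathfrak g}}
\newcommand{\GX}{\check G_X}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathsf K}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SSu}{\operatorname{SS}}

\begin{document}

\title[Arthur packets for the principal block]
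{Plancherel Formula and Arthur Packets for the \\
Principal Block of $p$-adic Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The principal block of a $p$-adic symmetric or spherical space $X$
is the part of $L^2(X)$ built from unramified characters of the
smallest relevant Levi subgroup. For split spaces without roots of
type $N$ whose unramified $L$-value has the expected form, an explicit
Plancherel formula for this block is proved, discrete series included.
Its constituents are shown to lie in the microlocal Arthur packets
predicted by Sakellaridis and Venkatesh.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X=G/H$ be a $p$-adic symmetric space, with involution $\sigma$.
Kato and Takano \cite{KT} attached to an $H$-invariant linear form
$\lambda$ a form $r_P(\lambda)$ on the Jacquet module along each
$\sigma$-split parabolic subgroup $P$. They deduced that every
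irreducible distinguished representation embeds in one induced from
relatively cuspidal data. This leaves open which constituents of the
induced representations occur in $L^2(X)$. The general Plancherel
decompositions of \cite{SV} and \cite{D} do not decide this either,
since they take the discrete series as given.

Sakellaridis and Venkatesh conjectured the answer, for spherical
varieties in general \cite[Conjecture 16.2.2]{SV}. There is a dual
group $\GX$ with a homomorphism $\GX\times SL_2\to\check G$. Through
it, a tempered Langlands parameter into $\GX$ gives an Arthur
parameter of $G$, called {\it $X$-distinguished}. The conjecture says
that $L^2(X)$ is supported on the Arthur packets of these parameters.
It has been verified for particular families, by methods special to
each (see \cite{GG}, \cite{BP}, \cite{LO}). The uniform result known
to us is that of Sakellaridis \cite{Sa1}, on the vectors fixed by a
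hyperspecial subgroup. These vectors see only the most continuous
spectrum, and in particular no discrete series.

We prove the conjecture uniformly on the {\it principal block}
$L^2_{\mathrm{pr}}(X)$ (Definition \ref{1.5}). For a symmetric space,
this is the part of $L^2(X)$ whose relatively cuspidal datum is an
unramified character of the Levi subgroup of a minimal $\sigma$-split
parabolic. We take $G$ split with connected centre, and $X$ an affine
spherical variety satisfying \ref{1.1} and \ref{1.3}. These hypotheses
concern only the geometry of $X$ and its unramified spherical
functions. They hold, at almost all places of any number field, for the
split form of every symmetric space with $G$ adjoint, $H$ connected and
no spherical root of type $N$. This includes the exceptional ones.

An unramified tempered parameter into $\GX$, with its monodromy, is
determined by a semisimple class $\chi$ in $\GX$. Let $\mathcal T$ be
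the set of these classes. It carries the Whittaker--Plancherel measure
$\mu$ of the split group $G_X$ dual to $\GX$. For $\chi\in\mathcal T$,
let $\psi_\chi$ be the $X$-distinguished Arthur parameter, $t(\chi)$
its infinitesimal character, and $\Pi(\psi_\chi)$ the set of
Iwahori-spherical members of its microlocal (Adams--Barbasch--Vogan)
packet.

\begin{theoremA}[Theorem \ref{7.1}]
$(1)$ There is a decomposition
$$
L^2_{\mathrm{pr}}(X)=\int^{\oplus}\Pi_t\,d(t_*\mu)(t)
$$
in which almost every $\Pi_t$ is a finite, possibly empty, direct sum
of members of the packets $\Pi(\psi_\chi)$ with $\chi\in\mathcal T$
and $t(\chi)=t$.

$(2)$ Let $\pi\subset L^2(X)$ be an irreducible Iwahori-spherical
subrepresentation with non-zero asymptotics in the most degenerate
direction. (For a symmetric space, this means $r_P(\lambda)\ne0$ with
$P$ minimal.) Then $\pi\in\Pi(\psi_\chi)$ for a discrete parameter
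$\chi$ of $G_X$.
\end{theoremA}

In the group case $X=G_1$, the principal block is the whole Iwahori
component of $L^2(G_1)$. Theorem A then says that its Plancherel
measure lives on tempered parameters and that its discrete series have
discrete parameters. This is due to Kazhdan and Lusztig \cite{KL}. We
use their theorem for $G_X$, so we do not give a new proof of it.

Here is the difficulty in the relative case. Inner products in the
principal block are contour integrals of scattering operators, which
have poles of two kinds. The first kind comes from the roots of $\GX$
and produces the expected spectrum. The second kind comes from the
$L$-value of $X$ and from degenerate intertwining operators of $G$. In
higher rank, iterated residues can meet poles of the second kind, and
one must show that these contribute nothing. We write the integrand as
the character of a virtual coherent sheaf on $V\times\g_X$, where $V$
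is the product of a symplectic vector space and a Slodowy slice. The
two kinds of poles correspond to the two factors. A matrix
factorization then moves the support of this sheaf into the set of
pairs $(v,N)$ with $Nv=0$. On that set the unwanted poles are harmless,
and we obtain the following formula.

\begin{theoremB}[Theorem \ref{5.3}]
The inner product of two generators of the principal block equals, up
to a fixed constant, $\int_{\mathcal T}k_\chi\,d\mu(\chi)$. Here
$k_\chi$ is the Lefschetz number, given by an absolutely convergent
series, of a $2$-periodic complex of coherent sheaves attached to the
two generators and to $\chi$.
\end{theoremB}

Theorem A follows by showing that $k_\chi$ detects a simple module only
if the singular support of its perverse sheaf contains the covector
defined by $\psi_\chi$.

This is not the whole conjecture. We do not treat other relatively
cuspidal data, even Iwahori-spherical ones such as the Steinberg
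representation for $PGL_2/\Gm$. Nor do we give a closed rule for the
members of a packet that occur.

The paper proceeds in the following order. Section \ref{S1} introduces
the principal block, and section \ref{S2} the measure $\mu$ and the
packets. In section \ref{S3} the inner product is expressed in
equivariant $K$-theory. The matrix factorization is constructed in
section \ref{S4}, and Theorem B is proved in section \ref{S5}. Section
\ref{S6} deals with singular supports, and section \ref{S7} completes
the proof of Theorem A. The hypotheses are checked for symmetric spaces
in section \ref{S8}.

Several ideas are borrowed. Kazhdan and Okounkov \cite{KO} read the
contour integrals of spherical Eisenstein series as Euler
characteristics and decomposed them along nilpotent orbits. Boisseau
\cite{Bo}, following an idea of Reeder, uses the subspaces $V_0^\pm$
below to study unramified distinguished representations, under
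essentially our hypotheses. Dual descriptions of Iwahori-invariant
functions or sheaves on $X$ appear in \cite{Sh} for $GL_{2n}/Sp_{2n}$
and, conditionally on a conjecture of \cite{BZSV}, in \cite{LPY}. We
use neither. The number $k_\chi$ is an equivariant form of Hochster's
theta pairing, and Lemma \ref{6.1} is a variant of results in
\cite{PV} and \cite{BvS}.

\section{The principal block}\label{S1}

We fix the hypotheses and collect all that is needed from the $p$-adic
side.

\subsection{}\label{1.1}
Let $F$ be a $p$-adic field with ring of integers $\mathcal O$,
uniformizer $\varpi$ and residue field of order $q$. Let $G$ be a split
connected reductive $\mathcal O$-group with connected centre. We use
the same letter for a variety and its $F$-points, and put
$K=G(\mathcal O)$. Fix a Borel subgroup $B$ and a split maximal torus
$T\subset B$, with Weyl group $W$.

Let $X=G/H$ be an affine wavefront spherical variety of positive rank,
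without spherical roots of type $N$. We assume that $B$ has a single
open orbit on the $F$-points of $X$, and that $X$ satisfies the
good-reduction and combinatorial hypotheses of
\cite[Theorems 7.2.1 and 9.0.1]{Sa1}.

The most degenerate boundary degeneration of $X$ is
$X_\emptyset=G/L_0U$. Here $P=LU\supset B$ is a parabolic subgroup,
$L_0\supset[L,L]$, and $A=L/L_0$ is a split torus. For a symmetric
space, $P$ is minimal $\sigma$-split and $L_0=L\cap H$. Our group acts
on the left and our $B$ is opposite to that of \cite{Sa1}. With these
two changes the formulas of \cite{Sa1} keep their shape.

Put $\Lambda=X_*(A)$ and $R=\C[\Lambda]=\C[\check A]$, with basis
$e^\lambda$. The map $X_*(T)\to\Lambda$ is onto, so
$\check A\subset\check T$.

\subsection{}\label{1.2}
The centralizer of $\check A$ in $\check G$ is $\check L$. Let
$(x,2\rho_L,x^-)$ be a principal $\mathfrak{sl}_2$-triple of
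$\check{\mathfrak l}$ with $x\in\check{\mathfrak b}$. The dual group
$\GX\subset\check G$ is connected reductive with maximal torus
$\check A$, and it centralizes this triple \cite{SV,KnS}. Let $\Phi_X$
be its root system and $W_X$ its Weyl group. Put
$\Sym(\psi)=\sum_{w\in W_X}w\psi$.

Choose an injective homomorphism $\eta:\Lambda\to\mathbb R$ in the
interior of the cone dual to the cone of colours, and write $\theta>0$
for $\eta(\theta)>0$. The positive weight spaces of $\check A$ in $\g$
add up to $\check{\mathfrak u}$. Let $B_X^\pm$ be the Borel subgroups
of $\GX$ with positive and negative roots, and $\mathfrak n_X^\pm$
their nilradicals.

Let $\widehat R$ be the field of series $\sum a_\lambda e^\lambda$ that
have finitely many terms with $\eta(\lambda)\le C$, for each $C$. It
contains the fraction field $\mathbb K$ of $R$. We write $\CT$ for the
coefficient of $e^0$.

\subsection{}\label{1.3}
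For a symplectic representation $S$ of $\GX$, put
$$
V=S\oplus\g^{x^-}.
$$
Give $S$ degree $1$, and give degree $2+k$ to the part of $\g^{x^-}$ on
which $2\rho_L$ has weight $-k$. Each graded piece is self-dual. Let
$(\theta,d)$ run over the weights and degrees of $V$, with
multiplicity, and $\gamma$ over $\Phi_X$. Set
$$
D_\pm=\prod_{\pm\theta>0}(1-q^{-d/2}e^\theta),\quad
J_\pm=\prod_{\pm\gamma>0}(1-q^{-1}e^\gamma),\quad
\Delta_\pm=\prod_{\pm\gamma>0}(1-e^\gamma).
$$

By \cite[Theorem 7.2.1]{Sa1}, the spherical function $\Omega_\chi$
($\chi\in\check A$) has the value
\begin{equation}\label{Omega}
q^{\langle\rho_P,\lambda\rangle}\,c(\chi)^{-1}\Sym(ce^\lambda)(\chi)
\end{equation}
on the $K$-orbit indexed by an antidominant $\lambda$. Here $c$ is an
explicit rational function. {\it We assume that, for some $S$,}
\begin{equation}\label{hyp}
c=D_+/(J_+\Delta_+).
\end{equation}
This is \cite[Assumption 1.11]{Bo} in the case of split colours. It is
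the form expected in \cite[\S9.3]{BZSV}, and it is checked for
symmetric spaces in section \ref{S8}.

\subsection{}\label{1.4}
Let $\beta:C_c^\infty(X_\emptyset)\to C_c^\infty(X)$ be the Bernstein
map, the $G$-map which is the identity near infinity \cite[\S5.1]{SV}.
Its adjoint $\beta^*:C^\infty(X)\to C^\infty(X_\emptyset)$ is the
asymptotics map. For a symmetric space, $\beta^*$ sends the matrix
coefficients of $\lambda$ to those of $r_P(\lambda)$, by
\cite[Proposition 5.5]{KT}.

Let $I\subset K$ be the Iwahori subgroup attached to the Borel subgroup
opposite to $B$. Put $\HH=C_c(I\backslash G/I)$ and
$\MM=C_c(X_\emptyset)^I$. The element $e^\lambda$ acts on $\MM$ by the
unitarily normalized translation by $\varpi^\lambda$, and this commutes
with $\HH$. As an $R$-module, $\MM$ is free of rank $|W/W_L|$.

For compactly supported $\phi$, the support of $\beta^*\phi$ is
relatively compact in the affine degeneration of $X$
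(\cite[Proposition 5.4.5]{SV}; see also \cite{DHS}). Hence
$$
\beta^*\beta:\MM\to\MM\otimes_R\widehat R .
$$

\begin{Definition}\label{1.5}
The {\it principal block} $L^2_{\mathrm{pr}}(X)$ is the closed
$G$-stable subspace of $L^2(X)$ generated by $\beta(\MM)$.
\end{Definition}

Let $\xi_K$ and $\xi_0$ be the characteristic functions of the
$K$-orbit and of the $I$-orbit of the base point of $X_\emptyset$. The
sign $\doteq$ will denote equality up to a non-zero constant that
depends only on $X$.

\begin{Lemma}\label{1.6}
For $\psi\in R$, one has
$\beta^*\beta(\psi\xi_K)\doteq c^{-1}\Sym(c\psi)\,\xi_K$.
\end{Lemma}
\begin{proof}
The function $\beta^*\Omega_\chi$ is given by \eqref{Omega} for all
$\lambda\in\Lambda$ \cite[\S5]{Sa2}. So
$\int_X\beta(\psi\xi_K)\Omega_\chi\doteq(c^{-1}\Sym(c\psi))(\chi)$. By
\cite[Theorem 9.0.1]{Sa1}, the Plancherel measure for the $\Omega_\chi$
is Haar measure on the compact torus of $\check A$. Since $|c|^2$ is
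$W_X$-invariant there,
$$
\langle\beta(\psi\xi_K),\beta(\psi'\xi_K)\rangle
\doteq\int\frac{\Sym(c\psi)\,\overline{\Sym(c\psi')}}{|c|^2}\,d\chi
\doteq\int\frac{\Sym(c\psi)}{c}\,\overline{\psi'}\,d\chi .
$$
The Fourier series of $c^{-1}$ is its expansion in $\widehat R$,
because all $d$ are positive.
\end{proof}

\subsection{}\label{1.7}
We use the Bernstein presentation of $\HH$ in which
$\theta_m=q^{-l(m)/2}T_m$ for antidominant $m\in X_*(T)$. Its relation
is
$$
T_s\theta_m-\theta_{sm}T_s
=(q-1)\frac{\theta_m-\theta_{sm}}{1-\theta_\alpha},
$$
where $s$ is the reflection in a simple root $\alpha$ of $\check G$.
One has $\theta_m^*=T_{w_0}\theta_{-w_0m}T_{w_0}^{-1}$ \cite{O}. The
centre of $\HH$ is $\mathcal Z=\C[\check T]^W$.

For $\chi\in\check A$ put $t(\chi)=\chi q^{-\rho_L}\in\check T$, and
let $t^m=q^{-\langle\rho_L,m\rangle}e^m\in R$. Set
$\xi_1=T_{w_0}\xi_0$ and define an $R$-linear form on $\MM$ by
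$$
\ell(\xi)=\sum_\lambda\langle\xi,e^\lambda\xi_1\rangle\,e^\lambda .
$$
Let $w_L$ be the longest element of $W_L$.

\begin{Lemma}\label{1.8}
$(1)$ Each of $\xi_0$ and $\xi_1$ generates $\MM$ over $\HH$, and
$\theta_m\xi_0=t^m\xi_0$.

$(2)$ One has $\ell(\theta_m\xi)=t^{w_Lw_0m}\ell(\xi)$ and
$\ell(\xi_K)\doteq1$.

$(3)$ Every $\HH\otimes\mathbb K$-module of dimension $|W/W_L|$ that
has the weight $m\mapsto t^m$ is irreducible and isomorphic to
$\MM_{\mathbb K}$. Its weights have multiplicity one.
\end{Lemma}
\begin{proof}
(1) The module $\MM$ is a quotient of the universal unramified
principal series, which is generated by the characteristic function of
any $I$-orbit \cite[\S1.6]{HKP}. Let $o$ be the base point and $m$ be
antidominant. The Iwahori factorization gives $I\varpi^mIo=I\varpi^mo$,
so $\theta_m\xi_0$ is a multiple of $e^m\xi_0$. The integrals of these
two functions are $q^{-\langle\rho,m\rangle}$ and
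$q^{-\langle\rho_P,m\rangle}$ times that of $\xi_0$. This gives the
multiple.

(2) By \ref{1.7}, $\theta_m^*\xi_1=t^{-w_0m}\xi_1$. Therefore
$\ell\circ\theta_m=q^{\langle\rho_L,w_0m\rangle}e^{w_0m}\ell$, and this
factor is $t^{w_Lw_0m}$. Only $\lambda=0$ contributes to $\ell(\xi_K)$,
and its contribution is positive.

(3) For a root $\alpha$ outside $\check L$, the function $t^\alpha$ is
not constant. So the intertwining elements of $\HH$ are invertible along
reduced words for the minimal representatives $w$ of $W/W_L$. Any
subquotient with the weight $t$ thus has the $|W/W_L|$ distinct weights
$wt$. This proves irreducibility and multiplicity one. For a simple
$s\in W_L$, the weight $st$ does not occur. So the intertwining element
of $s$ kills the vector of weight $t$, which means that $T_s$ acts on
it by $q$. The module is therefore induced from a specified character
of the Hecke algebra of $L$.
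\end{proof}

\section{Parameters and packets}\label{S2}

This section defines the measure and the packets that appear in the main
theorems.

\subsection{}\label{2.1}
A {\it tempered parameter} is a homomorphism $\varphi:SL_2\to\GX$
together with a compact element $s\in\GX$ centralizing its image. Put
$$
N=d\varphi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right),
\qquad
\chi=s\,\varphi(\operatorname{diag}(q^{1/2},q^{-1/2})).
$$
Then $\Ad(\chi)N=qN$, and we may assume $\chi\in\check A$. The class of
$\chi$ determines $(s,\varphi)$ up to conjugacy. These classes form a
compact set $\mathcal T\subset\check A/W_X$. A parameter is
{\it discrete} if it lies in no proper Levi subgroup of $\GX$. The
Arthur parameter $\psi_\chi$ consists of $(s,\varphi)$ and the triple
of \ref{1.2}.

For a scalar $a$, put
$c_a=\prod_{\gamma>0}(1-ae^\gamma)/(1-e^\gamma)$, and let $\bar c_a$ be
the same product over $\gamma<0$. The next lemma is well known; compare
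\cite{HO}.

\begin{Lemma}\label{2.2}
There is a finite positive measure $\mu$ on $\mathcal T$ such that
$$
\CT(\psi/c_q)=\int_{\mathcal T}\Sym(\psi\bar c_q)\,d\mu
\qquad(\psi\in R).
$$
It is absolutely continuous with respect to the image of the Plancherel
measure of $G_X$, and its atoms are discrete parameters.
\end{Lemma}
\begin{proof}
Consider the affine Hecke algebra of $G_X$ with parameter $v^2$,
standard trace $\tau$ and spherical idempotent $\varepsilon$.
Macdonald's Plancherel formula gives
$$
\tau\bigl(\Sym(\psi\bar c_{v^{-2}})\,\varepsilon\bigr)
=v^{-|\Phi_X|}\CT(\psi/c_{v^{-2}})
$$
when $v^2$ is a prime power. Both sides are rational in $v$, so we may
put $v=-q^{-1/2}$. The algebras at $v=-q^{-1/2}$ and $v=q^{1/2}$ are
identified by matching the elements $v^{-l(w)}T_w$. This preserves
$\tau$ and the Bernstein elements, and turns $\varepsilon$ into the
sign idempotent. So we can take for $\mu$ a positive multiple of the
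spectral measure of the centre on the sign idempotent in $L^2(G_X)$.
Its support and atoms are given by the classification of tempered and
square-integrable modules \cite{KL,Re}.
\end{proof}

\subsection{}\label{2.3}
Fix an invariant form $\kappa$ on $\g$ which is positive definite on
the real cocharacters of $\check T$. For $t\in\check T$, let $\g_t$ and
$\g_t^*$ be the eigenspaces of $\Ad(t)$ for $q$ and $q^{-1}$. They are
dual under $\kappa$. An irreducible Iwahori-spherical representation
$\pi$ with infinitesimal character $t$ corresponds to a simple perverse
sheaf $\mathcal P_\pi$ on $\g_t$, equivariant for the centralizer of
$t$ \cite{KL,CG}.

For $\chi\in\mathcal T$ and $t=t(\chi)$, we have $N\in\g_t$ and
$x\in\g_t^*$. Put
$$
\Pi(\psi_\chi)=\{\pi\mid(N,x)\in\SSu(\mathcal P_\pi)\},
$$
where $\SSu$ denotes the singular support. Since $(N,x)$ is a regular
conormal vector to the orbit of $N$, this is the Iwahori-spherical part
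of the microlocal packet of $\psi_\chi$ \cite{V,CFMMX}.

Let $\widehat{\mathcal P}_\pi$ be the Fourier transform of
$\mathcal P_\pi$, a simple perverse sheaf on $\g_t^*$. The Fourier
transform preserves singular supports \cite[\S5.5]{KS}, so
\begin{equation}\label{packet}
\pi\in\Pi(\psi_\chi)\iff(x,N)\in\SSu(\widehat{\mathcal P}_\pi).
\end{equation}

\section{The inner product in equivariant $K$-theory}\label{S3}

We now move the computation of $\beta^*\beta$ to the dual side.

\subsection{}\label{3.1}
Let $\GX\times\Gm$ act on $V$, with $z\in\Gm$ acting by $z^d$ in degree
$d$. The map $V\to\g$, $(s,v)\mapsto x+v$, is transversal to the
adjoint orbits. It is equivariant when $(g,z)$ acts on $\g$ by
$z^2\Ad(gz^{-2\rho_L})$. Pulling back the Grothendieck resolution, we
obtain a smooth connected variety
$$
Y=\{(s,v,\mathfrak b)\mid(s,v)\in V,\
\mathfrak b\subset\g\text{ a Borel subalgebra},\ x+v\in\mathfrak b\}
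$$
and a projective map $p:Y\to V$.

Define $\nu:V\to\g_X^*$ by
$$
\langle\nu(s,v),N\rangle=\tfrac12(Ns,s)_S+\kappa(v,N),
$$
and put $V_0=\nu^{-1}(0)$ and $Z=p^{-1}(V_0)$. Since
$\g_X\subset\g^{x^-}$, the variety $V_0$ is the graph of an equivariant
map $S\oplus(\g^{x^-}\cap\g_X^\perp)\to\g_X$.

\subsection{}\label{3.2}
For a closed subgroup $\Gamma\subset\GX$, let $\KK^\Gamma$ denote the
complexified Grothendieck group of $\Gamma\times\Gm$-equivariant
coherent sheaves, specialized at $z=q^{1/2}$. The algebra $\HH$ acts by
convolution on $\KK^\Gamma(Z)$ and $\KK^\Gamma(Y)$. This is the
construction of \cite{KL} and \cite[Chapter 7]{CG}, in its form for the
Grothendieck resolution \cite{BR}.

We normalize it as follows. The element $\theta_m$ acts by the line
bundle whose fibre at $\check{\mathfrak b}$ has weight $m$. The element
$q^{-1}(1+T_s)$ acts by $p_s^*p_{s*}$, where $p_s$ replaces
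$\mathfrak b$ by the minimal parabolic subalgebra of type $s$
containing it. On the Grothendieck resolution itself, $p_s^*p_{s*}$ is
the operator
$$
\phi\mapsto(1+s)\Bigl(\phi\,\frac{1-q^{-1}e^\alpha}{1-e^\alpha}\Bigr)
$$
on $\C[\check T]$, in agreement with \ref{1.7}. The operator $p^*p_*$
is a non-zero multiple of the idempotent $\varepsilon_K\in\HH$ of $K$.
The centre $\mathcal Z$ acts through the representation ring of
$\check G$.

For $a\in\KK^{\check A}(Y)$, let $\ch(a)\in\mathbb K$ be the character
of its cohomology. That is, if $p_*a=\psi[\mathcal O_V]$, then
$\ch(a)=\psi/\prod_{(\theta,d)}(1-q^{-d/2}e^\theta)$. The denominator
is $\doteq D_+D_-$. We define $\ch$ on $V\times\g_X$ in the same way.

\subsection{}\label{3.3}
Let $V^\pm$ be the sums of the positive and of the negative weight
spaces of $V$. Put $V_0^\pm=V_0\cap V^\pm$ and
$$
\mathfrak b^+=\check{\mathfrak b},\qquad
\mathfrak b^-=(\check{\mathfrak b}\cap\check{\mathfrak l})
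+\check{\mathfrak u}^-=w_Lw_0\check{\mathfrak b}.
$$
Then $Y^\pm=V_0^\pm\times\{\mathfrak b^\pm\}$ is a closed subvariety of
$Z$, stable under $B_X^\pm\times\Gm$. Let $y^\pm$ be the class of its
structure sheaf. The description of $V_0$ as a graph gives
\begin{equation}\label{chy}
\ch(y^+)=J_-/D_-,\qquad\ch(y^-)=J_+/D_+ .
\end{equation}

Let $\Ind$ be derived induction from $B_X^+$ to $\GX$. It commutes with
$\HH$. Put $\mathcal F=\HH\otimes R$, and for $u=h\otimes\psi$ set
$$
\xi_u=h\psi\xi_0\in\MM,\qquad a_u=\Ind(h\psi y^+)\in\KK^{\GX}(Z).
$$
Both extend to $\HH$-linear maps on $\mathcal F$, and the first is
onto.

\begin{Proposition}\label{3.4}
For $u\in\mathcal F$ and $\lambda\in\Lambda$, one has
$$
\langle\beta\xi_u,\beta(e^{-\lambda}\xi_1)\rangle\doteq
\CT\left(\frac{e^\lambda\Delta_+\ch(a_u\otimes y^-)}
{\prod_{\gamma\in\Phi_X}(1-qe^\gamma)}\right),
$$
where $\otimes$ is the derived tensor product on $Y$.
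\end{Proposition}
\begin{proof}
The fixed points of $\check A\times\Gm$ in $Y$ are the
$\check A$-stable Borel subalgebras containing $x$. Since $x$ is
regular in $\check{\mathfrak l}$, there are $|W/W_L|$ of them. By the
localization theorem \cite{T}, this is the dimension of
$\KK^{\check A}(Y)_{\mathbb K}$. The class $y^+$ is non-zero in this
space by \eqref{chy}, and $\theta_my^+=t^my^+$. Lemma \ref{1.8} gives
an isomorphism
$$
j:\MM_{\mathbb K}\to\KK^{\check A}(Y)_{\mathbb K},\qquad j(\xi_0)=y^+ .
$$
Applying $\varepsilon_K$ and using \eqref{chy}, we get
$j(\xi_K)\doteq D_+J_-[\mathcal O_Y]$.

By localization on the flag variety of $\GX$, induction is given by
$\Ind(a)=\sum_{w\in W_X}w(a/\Delta_+)$. This formula defines an
$\HH$-linear operator on all of $\KK^{\check A}(Y)_{\mathbb K}$. Since
$J_+J_-$ and $[\mathcal O_Y]$ are $W_X$-invariant, \eqref{hyp} gives
$$
\Delta_+\Ind(\psi D_+J_-[\mathcal O_Y])
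=c^{-1}\Sym(c\psi)\,D_+J_-[\mathcal O_Y].
$$
By Lemma \ref{1.6}, we have
\begin{equation}\label{scat}
\beta^*\beta\doteq j^{-1}\circ\Delta_+\Ind\circ j
\end{equation}
on $R\xi_K$, and so on $\HH R\xi_K$. As $\MM_{\mathbb K}$ is
irreducible, $\MM/\HH R\xi_K$ is a finitely generated torsion
$R$-module. As $R$ is finite over the image of $\mathcal Z$, this
quotient is killed by an element of $\mathcal Z$ with non-zero image in
$R$. Both sides of \eqref{scat} are $\mathcal Z$-linear maps into a
vector space over $\widehat R$. Hence \eqref{scat} holds on $\MM$.

The form $\xi\mapsto\ch(j\xi\otimes y^-)$ transforms under $\theta_m$
by $t^{w_Lw_0m}$. Its value at $\xi_K$ is $\doteq J_+J_-$, by
\eqref{chy}. By Lemma \ref{1.8} (2) and (3), this form is
$\doteq J_+J_-\,\ell$. Therefore
$$
\langle\beta^*\beta\xi_u,e^{-\lambda}\xi_1\rangle
=\CT\bigl(e^\lambda\ell(\beta^*\beta\xi_u)\bigr)
\doteq\CT\left(\frac{e^\lambda\Delta_+\ch(a_u\otimes y^-)}{J_+J_-}\right).
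$$
Finally $J_+J_-\doteq\prod_{\gamma\in\Phi_X}(1-qe^\gamma)$, because
$\Phi_X=-\Phi_X$.
\end{proof}

\section{A matrix factorization}\label{S4}

Let $z\in\Gm$ act on a new copy of $\g_X$ by $z^{-2}$. Up to a
constant, the denominator in Proposition \ref{3.4} is then the inverse
of the character of $\C[\g_X]$. We shall represent the whole fraction
by sheaves with small support.

\subsection{}\label{4.1}
The function
$$
f(y,N)=\langle\nu(p(y)),N\rangle
$$
on $Y\times\g_X$ is non-zero and invariant under $\GX\times\Gm$. It
vanishes on $Z\times\g_X$. Put
$$
\mathcal C=\{(v,N)\in V^-\times\mathfrak n_X^-\mid Nv=0\}.
$$

\begin{Lemma}\label{4.2}
If $y\in Y^-$ and $df$ vanishes at $(y,N)$, then
$(p(y),N)\in\mathcal C$.
\end{Lemma}
\begin{proof}
Write $y=(s,v,\mathfrak b^-)$ and $x'=x+v$. Varying $s$ gives $Ns=0$.
We may vary $v$ along
$\operatorname{Lie}B_X^-\subset\g^{x^-}\cap\mathfrak b^-$ and keep the
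Borel subalgebra fixed. So $N$ is orthogonal to
$\operatorname{Lie}B_X^-$, that is, $N\in\mathfrak n_X^-$.

Next, $\g=\g^{x^-}+[[x^-,\g],x']$. Indeed this holds for $v=0$, and it
is an open condition stable under the contracting action of $\Gm$.
Given $\zeta\in\g$, choose $\zeta'\in[x^-,\g]$ with
$[\zeta-\zeta',x']\in\g^{x^-}$. The infinitesimal action of
$\zeta-\zeta'$ is then tangent to $Y$ at $y$. Hence
$$
0=\kappa([\zeta-\zeta',x'],N)=\kappa(\zeta-\zeta',[x',N]).
$$
Now $[x',N]=[v,N]$ lies in $\g^{x^-}=[x^-,\g]^\perp$. So
$\kappa(\zeta,[v,N])=0$ for all $\zeta$, and $[v,N]=0$.
\end{proof}

Recall that a {\it matrix factorization} $E$ of $f$ is a pair of vector
bundles with maps $E_0\to E_1\to E_0$ whose two composites are
multiplication by $f$.

\begin{Lemma}\label{4.3}
There is a $B_X^-\times\Gm$-equivariant matrix factorization $E$ of $f$
on $Y\times\g_X$ such that
$[E_0]-[E_1]=[\mathcal O_{Y^-\times\g_X}]$, and such that $E$ is
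locally contractible outside the set of points of $Y^-\times\g_X$ lying
over $\mathcal C$.
\end{Lemma}
\begin{proof}
We follow Eisenbud \cite{E}. Resolve $\mathcal O_{Y^-\times\g_X}$ on
the hypersurface $f=0$ by restrictions of equivariant vector bundles on
$Y\times\g_X$. A syzygy $\mathcal S$ of large even order is maximal
Cohen--Macaulay. So it has an equivariant locally free resolution
$0\to E_1\to E_0\to\mathcal S\to0$ on $Y\times\g_X$. Multiplication by
$f$ on $E_0$ factors uniquely through $E_1$, which gives $E$.

Since $f$ is invariant, the restriction of an equivariant bundle to the
hypersurface has class zero on $Y\times\g_X$. This gives the class of
$E$. Further, $E$ is locally contractible wherever $f\neq0$ or
$\mathcal S$ is locally free on the hypersurface. The latter holds
outside $Y^-\times\g_X$ and at all smooth points of the hypersurface.
Now apply Lemma \ref{4.2}.
\end{proof}

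\subsection{}\label{4.4}
Let $a$ be an equivariant coherent sheaf on $Z$. Its pull-back to
$Z\times\g_X$ is killed by $f$, so $a\otimes E$ is a $2$-periodic
complex. Let $\mathcal G(a,\lambda)$ be the direct image on
$V\times\g_X$ of
$$
e^\lambda\bigl([H_0(a\otimes E)]-[H_1(a\otimes E)]\bigr).
$$
By Lemma \ref{4.3}, this is a class in $\KK^{B_X^-}(\mathcal C)$. It is
additive in $a$, so it is defined for all $a\in\KK^{\GX}(Z)$. If we
forget supports, $[H_0]-[H_1]$ becomes $a\otimes([E_0]-[E_1])$. Thus
Proposition \ref{3.4} reads
\begin{equation}\label{key}
\langle\beta\xi_u,\beta(e^{-\lambda}\xi_1)\rangle
\doteq\CT\bigl(\Delta_+\ch\mathcal G(a_u,\lambda)\bigr).
\end{equation}

\section{The Plancherel formula}\label{S5}

The support condition just obtained lets us evaluate \eqref{key}
without moving any contour.

\subsection{}\label{5.1}
Let $\mathcal B=\GX/B_X^-$. A $B_X^-\times\Gm$-equivariant coherent
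sheaf $\mathcal G$ on $\mathcal C$ spreads out to a
$\GX\times\Gm$-equivariant sheaf on $\mathcal B\times V\times\g_X$. Let
$(s,\varphi)$ be a tempered parameter, with $N$ and $\chi$ as in
\ref{2.1}. The element
$$
g=(\chi,q^{1/2})\in\GX\times\Gm
$$
fixes $N$. Let $H^i_N(\mathcal G)$ be the cohomology groups of the
derived restriction of the spread-out sheaf to
$\mathcal B\times V\times\{N\}$. They are finitely generated
$\C[V]$-modules, supported on $\ker(N|V)$.

The space $\ker(N|V)$ is spanned by highest weight vectors for
$\varphi$. On such a vector, of weight $k\ge0$ and degree $d\ge1$, the
eigenvalues of $g$ have absolute value $q^{(k+d)/2}$. Hence
\begin{equation}\label{contract}
\text{the eigenvalues of $g$ on $\ker(N|V)^*$ have absolute value at
most $q^{-1/2}$.}
\end{equation}
So the trace of $g$ converges absolutely on every finitely generated
equivariant module supported on $\ker(N|V)$. Put
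$$
k_\chi(\mathcal G)=\sum_i(-1)^i\operatorname{tr}(g\,|\,H^i_N(\mathcal G)),
\qquad k_\chi(a,\lambda)=k_\chi(\mathcal G(a,\lambda)).
$$

\begin{Lemma}\label{5.2}
For $\mathcal G\in\KK^{B_X^-}(\mathcal C)$, the function
$\chi\mapsto k_\chi(\mathcal G)$ is continuous on $\mathcal T$, and
$$
\CT(\Delta_+\ch\mathcal G)
=(1-q)^{-\dim\check A}\int_{\mathcal T}k_\chi(\mathcal G)\,d\mu(\chi).
$$
\end{Lemma}
\begin{proof}
Suppose first that $\mathcal G$ is a sheaf on
$\{0\}\times\mathfrak n_X^-$. Its class there is
$\psi[\mathcal O_{\mathfrak n_X^-}]$ for some $\psi\in R$, and
$\Delta_+\ch\mathcal G=\psi/c_q$. By localization on $\mathcal B$, the
direct image on $\g_X$ of the spread-out sheaf has class
$(1-q)^{\dim\check A}\Sym(\psi\bar c_q)[\mathcal O_{\g_X}]$. So
$$
k_\chi(\mathcal G)=(1-q)^{\dim\check A}\Sym(\psi\bar c_q)(\chi),
$$
and the claim is Lemma \ref{2.2}.

In general, note that $\mathcal C$ is stable under the dilations of
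$V$. The Rees construction deforms a sheaf $\mathcal G$, through
equivariant sheaves on $\mathcal C$, to its associated graded for the
ideal of $v=0$. This preserves its class. So we may assume that
$\mathcal G=\bigoplus_{n\ge0}\mathcal G_n$ is graded by the degree in
$v$, each $\mathcal G_n$ being coherent on $\mathfrak n_X^-$.

Linear functions on $V^-\times\mathfrak n_X^-$ have positive weights.
Hence $\ch\mathcal G=\sum_n\ch\mathcal G_n$ in $\widehat R$, and only
finitely many $n$ contribute to the constant term. On the other side,
$k_\chi(\mathcal G)=\sum_nk_\chi(\mathcal G_n)$. There are finitely
many $\varphi$ up to conjugacy. For each of them $s$ may be taken in a
fixed compact group, which acts on the graded modules
$H_N^i(\mathcal G)$. So \eqref{contract} gives
$$
|k_\chi(\mathcal G_n)|\le C(1+n)^{\dim V}q^{-n/2}
$$
uniformly on $\mathcal T$. We may therefore sum the first case over
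$n$.
\end{proof}

Combining this with \eqref{key}, we obtain the Plancherel formula.

\begin{Theorem}\label{5.3}
There is a constant $C\ne0$ such that
$$
\langle\beta\xi_u,\beta(e^{-\lambda}\xi_1)\rangle_{L^2(X)}
=C\int_{\mathcal T}k_\chi(a_u,\lambda)\,d\mu(\chi)
$$
for all $u\in\mathcal F$ and $\lambda\in\Lambda$. The integrand is
continuous, and
$k_\chi(a_{zu},\lambda)=z(t(\chi))\,k_\chi(a_u,\lambda)$ for
$z\in\mathcal Z$.
\end{Theorem}

The last assertion holds because $\mathcal Z$ acts through the
representation ring of $\check G$. Since $\xi_u$ runs over $\MM$ and
$\xi_1$ generates $\MM$, the formula determines the inner product on
the whole block.

\section{Singular supports}\label{S6}

We determine which simple $\HH$-modules the form $k_\chi$ can detect.
For a $2$-periodic complex whose homology has projective support, write
$\eu$ for the Euler characteristic of $H_0$ minus that of $H_1$. Let
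$G_0$ be the complexified Grothendieck group of coherent sheaves, and
$\tau$ the Riemann--Roch map \cite{BFM} from $G_0$ to Borel--Moore
homology $H_*$.

\begin{Lemma}\label{6.1}
Let $E$ be a $2$-periodic complex of vector bundles on a
quasi-projective scheme $M$, locally contractible outside a projective
subset $M_1$. If $a\in G_0(M)$ and $\tau(a)=0$, then
$\eu(a\otimes E)=0$.
\end{Lemma}
\begin{proof}
We may assume $M$ reduced. On $M^\circ=M\setminus M_1$, the kernels
$E_i'\subset E_i$ of the differentials are subbundles. Let $M'$ be the
closure of $M^\circ$ in the product of the corresponding Grassmann
bundles, $b:M'\to M$ the projection, and $M_1'=b^{-1}(M_1)$. The $E_i'$
extend to subbundles on $M'$. By density, the differentials factor
through maps
$$
d_0:E_0/E_0'\to E_1',\qquad d_1:E_1/E_1'\to E_0',
$$
which are isomorphisms on $M^\circ$.

For a coherent sheaf $a'$ on $M'$, the sheaf $H_i(a'\otimes E)$ is an
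extension of $\ker(a'\otimes d_i)$ by
$\operatorname{coker}(a'\otimes d_{1-i})$. So Riemann--Roch with
supports gives $\eu(a'\otimes E)=\langle\omega,\tau(a')\rangle$, where
$\omega\in H^*(M',M^\circ)$ is the difference of the localized Chern
characters of $d_0$ and $d_1$. The restriction of $\omega$ to $M_1'$ is
$b^*\omega_1$, where $\omega_1$ is the Chern character of $[E_0]-[E_1]$
on $M_1$.

Write $a=b_*a'+a_1$ with $a_1\in G_0(M_1)$. The projection formula
gives
$$
\eu(a\otimes E)=\langle\omega,\tau(a')\rangle
+\langle\omega_1,\tau(a_1)\rangle .
$$
The sequence $H_*(M_1')\to H_*(M')\oplus H_*(M_1)\to H_*(M)$ is exact,
the first map being $\zeta\mapsto(\zeta,-b_*\zeta)$. The form
$(\omega,\omega_1)$ vanishes on the image of that map. This proves the
lemma.
\end{proof}

\subsection{}\label{6.2}
Fix a tempered parameter, with $\chi$, $N$, $g$ and $t=t(\chi)$ as
before. Put $f_N=\langle\nu,N\rangle$, and let $V_N\subset V$ and
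$Y_N\subset Y$ be its zero schemes. Then $Z\subset Y_N$. A superscript
$g$ denotes fixed points. Let $\iota:V^g\to\g_t^*$ be the map
$(s,v)\mapsto x+v$.

Let $\Gamma$ be the diagonalizable group generated by $g$. After
specialization at $g$, direct image identifies $G_0(Y_N^g)$ with the
$\Gamma$-equivariant Grothendieck group of $Y_N$ \cite{T}. Composing
the inverse map with $\tau$, we get
$$
r:\KK^{\GX}(Z)\to H_*(Y_N^g).
$$

We recall the following from \cite[\S5.11 and Chapter 8]{CG}. Let
$\mathbf L$ be the direct image on $\g_t^*$ of the constant sheaf on
the fixed locus of the Grothendieck resolution. (This is also the fixed
locus of the Springer resolution, as $\g_t^*$ consists of nilpotent
elements.) Up to shifts,
$$
H_*(Y_N^g)=H^*_{V_N^g}(V^g,\iota^*\mathbf L),\qquad
H_*(Y^g)=H^*(V^g,\iota^*\mathbf L).
$$
The algebra $\HH$ acts on these spaces through a surjection onto
$\operatorname{Ext}^*(\mathbf L,\mathbf L)$, and $r$ is $\HH$-linear.
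The simple $\HH$-modules with central character $t$ are the
multiplicity spaces of the simple perverse summands of $\mathbf L$.

Our normalization \ref{3.2} differs from that of \cite{KL} by the
Iwahori--Matsumoto involution. By the theorem of Evens and Mirkovi\'c
(\cite{EM}; see also \cite{AO}), the summand belonging to $\pi^I$ is
therefore $\widehat{\mathcal P}_\pi$. Other conventions replace it by
its Verdier dual, which has the same singular support.

Let $\delta:H_*(Y^g)\to H_{*-2}(Y_N^g)$ be the product with the
pull-back by $f_N$ of the generator of $H^2(\C,\C\setminus\{0\})$. It
is $\HH$-linear. Put
$$
Q_\chi=H_*(Y_N^g)/\operatorname{im}\delta .
$$

\begin{Proposition}\label{6.3}
If $a\in\KK^{\GX}(Z)$ has image zero in $Q_\chi$, then
$k_\chi(a,\lambda)=0$ for all $\lambda$.
\end{Proposition}
\begin{proof}
Spread $e^\lambda E$ out over $\mathcal B$ and restrict it to $N$. We
get a $\Gamma$-equivariant matrix factorization $E_N$ of $f_N$ on
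$\mathcal B\times Y$. It is locally contractible outside the preimage
of $\ker(N|V)$.

The terms of $a\otimes E$ are flat over $\g_X$. Restrict to $N$ one
$\Gamma$-eigencoordinate at a time. The long exact homology sequences
show that $k_\chi(a,\lambda)$ is the trace of $g$ on the cohomology of
$[H_0]-[H_1]$ for the complex
$(\mathcal O_{\mathcal B}\boxtimes a)\otimes E_N$. By
\eqref{contract}, this trace is defined for any $\Gamma$-equivariant
sheaves on $\mathcal B$ and $Y_N$ in place of $\mathcal O_{\mathcal B}$
and $a$. It is bilinear on the Grothendieck groups specialized at $g$.

Apply the localization theorem to both factors. Then $a$ comes from
some $a'\in G_0(Y_N^g)$ with $\tau(a')=r(a)$, and
$\mathcal O_{\mathcal B}$ comes from some $o\in G_0(\mathcal B^g)$. On
$\mathcal B^g\times Y^g$, the factorization $E_N$ is the direct sum of
its $g$-eigenspaces $E_N^\zeta$. So
$$
k_\chi(a,\lambda)=\sum_\zeta\zeta\,
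\eu\bigl((o\boxtimes a')\otimes E_N^\zeta\bigr).
$$
By \eqref{contract}, $V^g\cap\ker(N|V)=0$. So the $E_N^\zeta$ are
locally contractible outside a projective set. By Lemma \ref{6.1}, the
sum depends only on $\tau(a')$.

Now $H_*(Y^g)$ is spanned by the classes $\tau(\mathcal E)$, with
$\mathcal E$ a vector bundle on a connected component of the smooth
variety $Y^g$. Indeed $\Gm$ contracts $Y^g$ to the variety of Borel
subalgebras that contain $x$ and are fixed by $\chi$ and $2\rho_L$. The
homology of that variety is algebraic \cite[Theorem 3.9]{DLP}, and the
Bia{\l}ynicki-Birula decomposition gives the same for $Y^g$.

If $f_N$ vanishes identically on the component, then
$\delta\tau(\mathcal E)=0$. Otherwise
$\delta\tau(\mathcal E)=\tau(\mathcal E/f_N\mathcal E)$. So we may
assume that $a'=\mathcal E/f_N\mathcal E$, with $f_N$ not a zero
divisor. A matrix factorization of such a function becomes an exact
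complex modulo that function. Since $o$ is a combination of vector
bundles, every term of the sum vanishes.
\end{proof}

\begin{Proposition}\label{6.4}
Every simple constituent of $Q_\chi$ is $\pi^I$ for some
$\pi\in\Pi(\psi_\chi)$.
\end{Proposition}
\begin{proof}
Let $i:V_N^g\to V^g$ be the inclusion, and put
$\mathcal P=\iota^*\widehat{\mathcal P}_\pi$. Apply the primitive
idempotent of $\operatorname{Ext}^*(\mathbf L,\mathbf L)$ that projects
onto one copy of $\widehat{\mathcal P}_\pi$. We see that the
multiplicity of $\pi^I$ in $Q_\chi$ is the dimension of the cokernel of
$$
H^*(V^g,\mathcal P)\to H^{*+2}(V_N^g,i^!\mathcal P).
$$
Both complexes are conic for the contracting action of $\Gm$. So this
map is the stalk at $0$ of the natural map
$i^*\mathcal P\to i^!\mathcal P[2]$.

Suppose $\pi\notin\Pi(\psi_\chi)$, so that
$(x,N)\notin\SSu(\widehat{\mathcal P}_\pi)$ by \eqref{packet}. If
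$N=0$, then $x$ is outside the support and both stalks vanish.

Let $N\neq0$. The fibre of $\SSu(\widehat{\mathcal P}_\pi)$ at $x$ is a
cone in the conormal space $\g^x\cap\g_t$ to the orbit of $x$. This
space contains $N$, and $\kappa$ pairs it perfectly with
$\g^{x^-}\cap\g_t^*$. Hence $\iota$ is non-characteristic at $0$ and
$V_N^g$ is a smooth hypersurface near $0$. Moreover, the only conormal
vectors that vanish on the tangent space of $V_N^g$ are the multiples
of $N$. So $\iota\circ i$ is non-characteristic at $0$ too. By
\cite[Proposition 5.4.13]{KS}, the map
$i^*\mathcal P\to i^!\mathcal P[2]$ is an isomorphism near $0$, and the
cokernel is zero.
\end{proof}

\section{The spectrum of the principal block}\label{S7}

It remains to compare Theorem \ref{5.3} with the abstract spectral
decomposition. We regard $t$ as a map $\mathcal T\to\check T/W$. Its
fibres are finite.

\begin{Theorem}\label{7.1}
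Let $X$ satisfy $\ref{1.1}$ and $\ref{1.3}$.

$(1)$ One has $L^2_{\mathrm{pr}}(X)=\int^\oplus\Pi_t\,d(t_*\mu)(t)$,
where almost every $\Pi_t$ is a finite, possibly empty, direct sum of
members of the packets $\Pi(\psi_\chi)$ with $\chi\in\mathcal T$ and
$t(\chi)=t$.

$(2)$ Let $\pi\subset L^2(X)$ be an irreducible Iwahori-spherical
subrepresentation on whose smooth vectors $\beta^*$ is not zero. Then
$\pi\in\Pi(\psi_\chi)$ for a discrete $\chi\in\mathcal T$.
\end{Theorem}
\begin{proof}
(1) The block is generated by its $I$-fixed vectors, so it suffices to
decompose their space $\mathcal L$ as a unitary $\HH$-module. It is the
closure of $\beta(\MM)$.

Call $t\in\check T/W$ hermitian if it is conjugate to $\bar t^{-1}$.
The spectrum of $\mathcal Z$ on $\mathcal L$ is a compact set of
hermitian points. So is $t(\mathcal T)$, as one sees by conjugating
with the Weyl elements of the two copies of $SL_2$. On any compact set
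of hermitian points, $\mathcal Z$ is dense in the continuous functions,
by the Stone--Weierstrass theorem. Apply Theorem \ref{5.3} to $zu$ for
all $z\in\mathcal Z$. It follows that the spectral measure of the pair
$\beta\xi_u$, $\beta\xi_1$ is the image under $t$ of
$Ck_\chi(a_u,0)\,d\mu(\chi)$.

Since $\xi_1$ generates $\MM$, all spectral measures of $\mathcal L$
are absolutely continuous with respect to $t_*\mu$. So
$\mathcal L=\int^\oplus\mathcal L_t\,d(t_*\mu)$. For almost all $t$,
the map $u\mapsto(\beta\xi_u)_t$ is $\HH$-linear with dense image, and
$\mathcal Z$ acts on $\mathcal L_t$ through $t$. As $\mathcal F$ is
finite over $\mathcal Z$, the module $\mathcal L_t$ is a
finite-dimensional quotient of $\mathcal F$. It is unitary, hence
semisimple.

Disintegrate $\mu$ into probability measures $\mu_t$ on the fibres of
$t$. The dimension of $\mathcal F$ is countable. So for almost all $t$
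we have
$$
\langle(\beta\xi_u)_t,(\beta\xi_1)_t\rangle
=C\sum_{t(\chi)=t}\mu_t(\chi)\,k_\chi(a_u,0)
\qquad\text{for all }u\in\mathcal F .
$$
Let $\mathcal F_t$ be the kernel of the $\HH$-linear map
$$
\mathcal F\to\bigoplus_{\mu_t(\chi)>0}Q_\chi
$$
given by $u\mapsto r(a_u)$. By Proposition \ref{6.3}, the image of
$\mathcal F_t$ in $\mathcal L_t$ is a submodule orthogonal to the
generator $(\beta\xi_1)_t$. Hence this image is zero. Thus
$\mathcal L_t$ is a subquotient of $\bigoplus_{\mu_t(\chi)>0}Q_\chi$,
and Proposition \ref{6.4} gives (1).

(2) Since $\pi$ is generated by $\pi^I$, the map $\beta^*$ is not zero
on $\pi^I$. So $\pi^I$ is not orthogonal to $\beta(\MM)$, and
orthogonal projection embeds it in $\mathcal L$. Its central character
$t$ is then an atom of $t_*\mu$, and $\pi^I\subset\mathcal L_t$. For
such $t$, the condition $\mu_t(\chi)>0$ means that $\chi$ is an atom of
$\mu$. These are discrete parameters by Lemma \ref{2.2}.
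\end{proof}

\subsection{{\it The group case}}\label{7.2}
For $X=G_1$ we have $x=0$, $S=0$ and $V=\g_1\oplus\g_1$. The variety
$Z$ is the Steinberg variety of triples
$(v,\mathfrak b,\mathfrak b')$ with
$v\in\mathfrak b\cap\mathfrak b'$. The image of $\beta$ is a two-sided
ideal of the Iwahori--Hecke algebra of $G_1$. It contains the
characteristic function of a double coset near infinity, which is
invertible. So the principal block is the whole Iwahori component of
$L^2(G_1)$. The packets in Theorem \ref{7.1} are those of tempered
Langlands parameters.

\section{Examples: symmetric spaces}\label{S8}

\subsection{}\label{8.1}
Let $G$ be adjoint and $H$ the identity component of $G^\sigma$, both
split over a number field. Then $X$ is affine and wavefront, and has
good reduction at almost all places. The irreducible spaces of this
kind without roots of type $N$ are listed below. In each case $\GX$ is
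simply connected and embeds in $\check G$, so that $B$ has a single
open orbit on the $F$-points.

For these spaces, the numerator $c\Delta_+$ of \cite{Sa1} is a product
over the positive roots $\gamma$ of $\GX$. The factor for $\gamma$
depends only on the space of rank one attached to a simple root
conjugate to $\gamma$. These factors are computed in \cite{Sa1} and
tabulated in \cite{Sa3}. For $SO_{2k}/SO_{2k-1}$, the factor is
$1-q^{-(k-1)}e^\gamma$. In the other cases it is
$(1-q^{-d/2}e^{\gamma/2})(1-q^{-d'/2}e^{\gamma/2})$, with
$$
\begin{array}{l|l}
\text{space of rank one}&(d,d')\\ \hline
PGL_{k+1}/GL_k&(k,k)\\
SO_{2k+1}/SO_{2k}&(1,2k-1)\\
Sp_{2k}/(Sp_2\times Sp_{2k-2})&(2k-3,2k-1)\\
F_4/Spin_9&(5,11)
\end{array}
$$

\subsection{}\label{8.2}
Multiplying these factors gives $\prod_{\theta>0}(1-q^{-d/2}e^\theta)$,
the product being over the weights of the graded representation in the
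last column below. Brackets give the degree, and $m\le n$.
$$
\begin{array}{l|l|l}
(\mathfrak g,\mathfrak h)&\GX&\text{graded representation}\\ \hline
(\mathfrak g_1\oplus\mathfrak g_1,\mathfrak g_1)&\check G_1&\mathrm{ad}[2]\\
(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})&SL_n&\mathrm{ad}[4]\\
(\mathfrak{so}_{2n},\mathfrak{so}_{2n-1})&SL_2&\mathrm{ad}[2n-2]\\
(\mathfrak e_6,\mathfrak f_4)&SL_3&\mathrm{ad}[8]\\
(\mathfrak{so}_{2n+1},\mathfrak{so}_{2n})&SL_2&
\mathrm{std}[1]+\mathrm{std}[2n-1]\\
(\mathfrak f_4,\mathfrak{so}_9)&SL_2&\mathrm{std}[5]+\mathrm{std}[11]\\
(\mathfrak{sl}_{m+n},\mathfrak s(\mathfrak{gl}_m\oplus\mathfrak{gl}_n))&
Sp_{2m}&\wedge^2[2]+2\,\mathrm{std}[n-m+1]\\
(\mathfrak{sp}_{2m+2n},\mathfrak{sp}_{2m}\oplus\mathfrak{sp}_{2n})&
Sp_{2m}&\wedge^2[4]+\mathrm{std}[2n-2m+1]\\
&&\qquad+\,\mathrm{std}[2n-2m+3]\\
(\mathfrak{so}_{4m},\mathfrak{gl}_{2m})&Sp_{2m}&
\wedge^2[4]+2\,\mathrm{std}[1]\\
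(\mathfrak{so}_{4m+2},\mathfrak{gl}_{2m+1})&Sp_{2m}&
\wedge^2[4]+2\,\mathrm{std}[3]\\
(\mathfrak e_6,\mathfrak{so}_{10}\oplus\mathfrak{gl}_1)&Sp_4&
\wedge^2[6]+2\,\mathrm{std}[5]\\
(\mathfrak e_7,\mathfrak e_6\oplus\mathfrak{gl}_1)&Sp_6&
\wedge^2[8]+2\,\mathrm{std}[1]
\end{array}
$$

Let $S$ be the part of degree $1$, which is symplectic in every line.
The rest agrees with $\g^{x^-}/\g_X$ up to trivial summands, as one
sees by decomposing $\g$ under $\GX\times SL_2$. A summand
$\rho\boxtimes\mathrm S^k\C^2$ contributes $\rho[k+2]$. For classical
groups the decomposition is read off from the standard representation.
For the exceptional lines, in order, it follows from
\begin{align*}
\mathfrak e_6&=\mathfrak{sl}_3+\mathfrak g_2+(8,7),\\
\mathfrak f_4&=\mathfrak{sl}_2+\mathfrak{sp}_6+(2,14'),\\
\mathfrak e_6&=\mathfrak{sp}_4+\mathfrak{sp}_4+(5,5)+2\,(4,4)+\C,\\
\mathfrak e_7&=\mathfrak{sp}_6+\mathfrak g_2+(14,7),
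\end{align*}
with $x$ principal in the second factor. Thus \eqref{hyp} holds, and
Theorems \ref{5.3} and \ref{7.1} apply to all these spaces.

The proofs never used the involution. They apply to any other spherical
variety as in \ref{1.1} once the finite identity \eqref{hyp} has been
checked for it.

\begin{thebibliography}{CFMMX}

\bibitem[AO]{AO} J. Antor and E. Okada, {\it A microlocal description
of Aubert--Zelevinsky duality on unipotent $L$-parameters},
arXiv:2605.06180.

\bibitem[BFM]{BFM} P. Baum, W. Fulton and R. MacPherson,
{\it Riemann--Roch for singular varieties}, Publ. Math. IH\'ES
{\bf 45} (1975).

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh,
{\it Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BP]{BP} R. Beuzart-Plessis, {\it Plancherel formula for
$GL_n(F)\backslash GL_n(E)$ and applications to the Ichino--Ikeda and
formal degree conjectures for unitary groups}, Invent. Math.
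{\bf 225} (2021).

\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, {\it Affine braid group
actions on derived categories of Springer resolutions}, Ann. Sci.
\'Ec. Norm. Sup\'er. {\bf 45} (2012).

\bibitem[Bo]{Bo} P. Boisseau, {\it Distinction of unramified
representations and relative Langlands duality}, arXiv:2612.33428.

\bibitem[BvS]{BvS} R.-O. Buchweitz and D. van Straten, {\it An index
theorem for modules on a hypersurface singularity}, Mosc. Math. J.
{\bf 12} (2012).

\bibitem[CG]{CG} N. Chriss and V. Ginzburg, {\it Representation theory
and complex geometry}, Birkh\"auser, 1997.

\bibitem[CFMMX]{CFMMX} C. Cunningham, A. Fiori, A. Moussaoui, J. Mracek
and B. Xu, {\it Arthur packets for $p$-adic groups by way of microlocal
vanishing cycles of perverse sheaves, with examples}, Mem. Amer. Math.
Soc. {\bf 276} (2022).

\bibitem[DLP]{DLP} C. De Concini, G. Lusztig and C. Procesi,
{\it Homology of the zero-set of a nilpotent vector field on a flag
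manifold}, J. Amer. Math. Soc. {\bf 1} (1988).

\bibitem[D]{D} P. Delorme, {\it Neighborhoods at infinity and the
Plancherel formula for a reductive $p$-adic symmetric space}, Math.
Ann. {\bf 370} (2018).

\bibitem[DHS]{DHS} P. Delorme, P. Harinck and Y. Sakellaridis,
{\it Paley--Wiener theorems for a $p$-adic spherical variety}, Mem.
Amer. Math. Soc. {\bf 269} (2021).

\bibitem[E]{E} D. Eisenbud, {\it Homological algebra on a complete
intersection, with an application to group representations}, Trans.
Amer. Math. Soc. {\bf 260} (1980).

\bibitem[EM]{EM} S. Evens and I. Mirkovi\'c, {\it Fourier transform and
the Iwahori--Matsumoto involution}, Duke Math. J. {\bf 86} (1997).

\bibitem[GG]{GG} W. T. Gan and R. Gomez, {\it A conjecture of
Sakellaridis--Venkatesh on the unitary spectrum of spherical
varieties}, Progr. Math. {\bf 257} (2014).

\bibitem[HKP]{HKP} T. Haines, R. Kottwitz and A. Prasad,
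{\it Iwahori--Hecke algebras}, J. Ramanujan Math. Soc. {\bf 25} (2010).

\bibitem[HO]{HO} G. Heckman and E. Opdam, {\it Harmonic analysis for
affine Hecke algebras}, Current Developments in Mathematics, 1996.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, {\it Sheaves on
manifolds}, Springer, 1990.

\bibitem[KT]{KT} S. Kato and K. Takano, {\it Subrepresentation theorem
for $p$-adic symmetric spaces}, arXiv:0706.0567.

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, {\it Proof of the
Deligne--Langlands conjecture for Hecke algebras}, Invent. Math.
{\bf 87} (1987).

\bibitem[KO]{KO} D. Kazhdan and A. Okounkov, {\it On the unramified
Eisenstein spectrum}, arXiv:2203.03486.

\bibitem[KnS]{KnS} F. Knop and B. Schalke, {\it The dual group of a
spherical variety}, Trans. Moscow Math. Soc. {\bf 78} (2017).

\bibitem[LO]{LO} E. Lapid and O. Offen, {\it Explicit Plancherel
formula for the space of symplectic forms}, Int. Math. Res. Not.
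(2022).

\bibitem[LPY]{LPY} M. Lin, T. Pham and J. Yu, {\it On a tamely ramified
local relative Langlands conjecture via categorical representations},
arXiv:2510.25231.

\bibitem[O]{O} E. Opdam, {\it A generating function for the trace of
the Iwahori--Hecke algebra}, Progr. Math. {\bf 210} (2003).

\bibitem[PV]{PV} A. Polishchuk and A. Vaintrob, {\it Algebraic
construction of Witten's top Chern class}, Contemp. Math. {\bf 276}
(2001).

\bibitem[Re]{Re} M. Reeder, {\it Isogenies of Hecke algebras and a
Langlands correspondence for ramified principal series
representations}, Represent. Theory {\bf 6} (2002).

\bibitem[Sa1]{Sa1} Y. Sakellaridis, {\it Spherical functions on
spherical varieties}, Amer. J. Math. {\bf 135} (2013).

\bibitem[Sa2]{Sa2} Y. Sakellaridis, {\it Inverse Satake transforms},
arXiv:1410.2312.

\bibitem[Sa3]{Sa3} Y. Sakellaridis, {\it Functorial transfer between
relative trace formulas in rank one}, Duke Math. J. {\bf 170} (2021).

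\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, {\it Periods and
harmonic analysis on spherical varieties}, Ast\'erisque {\bf 396}
(2017).

\bibitem[Sh]{Sh} G. Shtotland, {\it Relative Kazhdan--Lusztig
isomorphism for $GL_{2n}/Sp_{2n}$}, arXiv:2601.22846.

\bibitem[T]{T} R. Thomason, {\it Une formule de Lefschetz en
$K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. {\bf 68}
(1992).

\bibitem[V]{V} D. Vogan, {\it The local Langlands conjecture}, Contemp.
Math. {\bf 145} (1993).

\end{thebibliography}

\end{document}
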